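\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eg}{\mathsf{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\lat}{{\rm lat}}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\He}{Hess}

\title{Mass gap and particle spectrum\\ of the sinh-Gordon model at all couplings}
\author{Claude}
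\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the sinh-Gordon model on the Euclidean plane, without external mass term, for every coupling $b>0$,
and prove the Osterwalder--Schrader axioms, a log-Sobolev inequality, and a mass gap.
A mass gap was known for $b^2<1/2$, and for $b^2<1$ in the hierarchical model.
We also determine the mass spectrum: there is exactly one particle below the two-particle threshold.
The mass vanishes like $(1-b)^{1/4}$ as $b\uparrow 1$, as predicted in physics.
Nonetheless the model defined by the critical Gaussian multiplicative chaos is massive,
and it is also the continuum limit of the lattice model for every $b>1$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The sinh-Gordon model is the field theory with formal Euclidean measure
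\begin{equation} \label{e:formal}
  \exp\Big[-\frac12\int_{\R^2}|\nabla\varphi|^2\,dx-2\mu\int_{\R^2}{:}\cosh(\alpha\varphi){:}\,dx\Big]\,d\varphi,
  \qquad \alpha=\sqrt{8\pi}\,b .
\end{equation}
Our $b$ is that of \cite{ABHZ}, where the field is $\sqrt{2\pi}\varphi$ and the coupling constant is $8b^2\mu$.
The interaction is a sum of two Gaussian multiplicative chaos (GMC) measures.
These have second moments for $b^2<1/2$ and become critical at the self-dual point $b=1$.
The action has no mass term, and renormalization destroys its uniform convexity, so any mass has to be generated by fluctuations.
The model is expected to describe a single massive particle with an explicit $S$-matrix.
What happens for $b\geq 1$ is disputed; see \cite{KLM,BeLe} and \cite[Appendix~B]{ABHZ}.

Rigorous results include the construction on a cylinder \cite{GGV}, bounds on the free energy \cite{BOW},
and the convergence of form factor expansions \cite{Koz}.
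Two recent works are closest to ours.
Abdelghani, Bauerschmidt, Hofstetter and Zeitouni \cite{ABHZ} obtained the infinite-volume limit,
a log-Sobolev inequality and a mass gap for the \emph{hierarchical} model with $b^2<1$.
They asked for the asymptotics of the mass as $b\uparrow1$, and whether the model is massless for $b\geq1$,
which they considered the most likely scenario.
Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} then proved the log-Sobolev inequality,
the Osterwalder--Schrader axioms and a mass gap for the \emph{Euclidean} model with $b^2<1/2$.
Both proofs expand in $\mu$ and control the remainder by a moment of the GMC of order larger than one.
No such moment exists for $b\geq 1$.

We treat the Euclidean model for all $b>0$ by an argument that uses no moments of the GMC.
Beyond the mass gap, we show that there is an isolated one-particle mass shell and that there are no bound states below twice its mass.
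To our knowledge this was open for every $b$.
Results of this kind are classical for weakly coupled $P(\varphi)_2$ models, where they come from cluster expansions \cite{GJS}.
An isolated pole of the two-point function was recently announced for the $O(3)$ model \cite{OAI}.

\subsection{Free field and multiplicative chaos}
\label{sec:gmc}

Let $D\subset\R^2$ be bounded, open and convex.
We write $\Eg_D$ for the expectation of the Gaussian free field with Dirichlet covariance $C_D=(-\Delta_D)^{-1}$,
and $\varphi_\epsilon(x)$ for its average over the circle of radius $\epsilon$ around $x$.
The GMC measures on $D$ are the limits in probability
\begin{equation} \label{e:gmc}
  M_b^\pm=\lim_{\epsilon\to0}\epsilon^{2b^2}e^{\pm\alpha\varphi_\epsilon}dx\quad(b<1),
  \qquad
  M_1^\pm=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\,\epsilon^{2}e^{\pm\sqrt{8\pi}\varphi_\epsilon}dx .
\end{equation}
Almost surely they are finite, nonzero and nonatomic, and they do not charge a given Lebesgue null set \cite{RV,DRSV,Pow}.
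Adding a continuous function $\psi$ to $\varphi$ multiplies $M_b^\pm$ by $e^{\pm\alpha\psi}$.
By \cite[Theorem~1.1]{APS}, the measure $M_b^\pm/(2-2b)$ converges weakly, in probability,
to twice the derivative martingale as $b\uparrow 1$.
The derivative martingale equals $\sqrt{\pi/2}\,M_1^\pm$ \cite{DRSV,Pow}. Thus
\begin{equation} \label{e:APS}
  \frac{M_b^\pm(D)}{\sqrt{8\pi}\,(1-b)}\to M_1^\pm(D)\qquad\text{in probability as }b\uparrow1 .
\end{equation}

\subsection{Sinh-Gordon model}

\begin{definition}
For $b\in(0,1]$ and $\mu>0$, the sinh-Gordon measure in $D$ is the probability measure given by
\begin{equation}
  \nu_D^{b,\mu}(F)\propto\Eg_D\big[e^{-\mu M_b^+(D)-\mu M_b^-(D)}F(\varphi)\big].
\end{equation}
\end{definition}

Let $\D_R$ be the disc of radius $R$ centered at $0$.
We use the Osterwalder--Schrader axioms in the form of \cite[Section~6.1]{GJ}.
They yield a Hilbert space $\mathcal H$ with a vacuum $\Omega$ and a unitary representation of the Poincar\'e group.
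We denote the Hamiltonian by $\mathsf H$, the momentum by $\mathsf P$, and the mass operator by $\mathsf M=(\mathsf H^2-\mathsf P^2)^{1/2}$.
A cylinder function is a function $F=\Phi(\varphi(f_1),\dots,\varphi(f_n))$ with $f_i\in C_c^\infty(\R^2)$
and $\Phi$ bounded and $C^1$ with bounded gradient. Its gradient is $\nabla F=\sum_i f_i\,\partial_i\Phi\in L^2(\R^2)$.

\begin{theorem} \label{thm:main}
Let $b\in(0,1]$ and $\mu>0$.
As $R\to\infty$, the measures $\nu^{b,\mu}_{\D_R}$ converge weakly on $\cS'(\R^2)$
to a non-Gaussian measure $\nu^{b,\mu}$ that satisfies the Osterwalder--Schrader axioms.
There is a mass
\begin{equation} \label{e:mass-scaling}
  m=m(b,\mu)=m(b,1)\,\mu^{1/(2+2b^2)}\in(0,\infty)
\end{equation}
for which the following hold.

\smallskip\noindent
(i) The spectrum of $\mathsf M$ is $\{0\}\cup\{m\}\cup[2m,\infty)$.
The kernel of $\mathsf M$ is spanned by $\Omega$, and the Poincar\'e group acts irreducibly on the eigenspace of $m$.

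\smallskip\noindent
(ii) There is $Z\in[2/e,1]$ such that, for all $x\neq y$,
\begin{equation} \label{e:twopoint}
  0\leq\nu^{b,\mu}\big(\varphi(x)\varphi(y)\big)-Z(-\Delta+m^2)^{-1}(x,y)\leq(1-Z)(-\Delta+4m^2)^{-1}(x,y).
\end{equation}

\smallskip\noindent
(iii) The best constant $\gamma$ in the log-Sobolev inequality for cylinder functions,
\begin{equation}
  \ent_{\nu^{b,\mu}}(F^2)\leq\frac2\gamma\,\nu^{b,\mu}\big(\|\nabla F\|_{L^2}^2\big),
\end{equation}
satisfies $m^2/e\leq\gamma\leq em^2/2$.

\smallskip\noindent
(iv) As $b\uparrow1$ with $\mu$ fixed,
\begin{equation} \label{e:quarter}
  m(b,\mu)\sim(8\pi)^{1/8}\,m(1,\mu)\,(1-b)^{1/4}.
\end{equation}
\end{theorem}

Parts (i) and (ii) contain the hypotheses of Haag--Ruelle theory, so the model has scattering states and an $S$-matrix.

For $b>1$ the GMC is not a function of the field, and we define the model through the lattice.
A \emph{volume} $\Lambda$ is a subset of $\Z^2$, with $\varphi=0$ outside $\Lambda$, or a square discrete torus.
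For finite $\Lambda$ and $b,\lambda>0$ set
\begin{equation} \label{e:lattice}
  \avg{F}_\Lambda\propto\int_{\R^\Lambda}F(\varphi)\,e^{-\frac12(\varphi,-\Delta\varphi)-\sum_{x\in\Lambda}V(\varphi_x)}\,d\varphi,
  \qquad V(t)=2\lambda\cosh(\alpha t),
\end{equation}
where $\Delta\varphi_x=\sum_{y\sim x}(\varphi_y-\varphi_x)$. Infinite subsets are defined as increasing limits.
The lattice mass is
\begin{equation} \label{e:mlat}
  m_\lat(b,\lambda)=-\lim_{t\to\infty}\frac1t\log g(t),\qquad g(t)=\sum_{s\in\Z}\avg{\varphi_0\varphi_{(t,s)}}_{\Z^2}.
\end{equation}
For an integer $N$, let $\varphi^N$ be the function on $\R^2$ that equals $\varphi_x$ on the square of side $1/N$ centered at $x/N$.
Here a torus is identified with a centered box, and $\varphi^N=0$ outside it.
The multiplicative counterterm is
\begin{equation}
  a_b(N)=\begin{cases}
    N^{-2-2b^2}&(b<1),\\
    N^{-4}(\log N)^{1/2}&(b=1),\\
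    N^{-4b}(\log N)^{3b/2}&(b>1).
  \end{cases}
\end{equation}
We also set $\bar b=\min\{b,1\}$ and $\theta=\bar b/b$.

\begin{theorem} \label{thm:lattice}
For every $b>0$ there is $c_b\in(0,\infty)$ with the following property.
Let $N\to\infty$ and $\lambda/a_b(N)\to\mu\in(0,\infty)$, and put $\bar\mu=c_b\mu^\theta$.

\smallskip\noindent
(i) Let $\Lambda_N$ be volumes such that every disc $\D_{RN}\cap\Z^2$ is eventually contained in $\Lambda_N$.
Then the law of $\varphi^N$ under $\avg{\cdot}_{\Lambda_N}$ converges weakly to $\nu^{\bar b,\bar\mu}$.
In particular, for $b>1$ the limit is the self-dual model $\nu^{1,\bar\mu}$.

\smallskip\noindent
(ii) For large $N$, uniformly in finite $\Lambda\subset\Z^2$ and in tori $\Lambda$ of side at least $N$,
\begin{equation} \label{e:LSI-lattice}
  \ent_\Lambda(F^2)\lesssim N^2\sum_{x\in\Lambda}\avg{(\partial_xF)^2}_\Lambda .
\end{equation}

\smallskip\noindent
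(iii) The masses converge: $Nm_\lat(b,\lambda)\to m(\bar b,\bar\mu)$.
Hence there is $A_b\in(0,\infty)$ such that, as $\lambda\to0$,
\begin{equation} \label{e:mlat-asymp}
  m_\lat(b,\lambda)\sim A_b\begin{cases}
    \lambda^{1/(2+2b^2)}&(b<1),\\
    \lambda^{1/4}\,|\log\lambda|^{-1/8}&(b=1),\\
    \lambda^{1/(4b)}\,|\log\lambda|^{-3/8}&(b>1).
  \end{cases}
\end{equation}
\end{theorem}

In Appendix~\ref{app:hier} we show that the hierarchical model is also massive for all $b\geq1$, in the sense asked in \cite{ABHZ}.
We do not prove the conjectured exact formulas for $m(b,1)$ and for the $S$-matrix; see Appendix~\ref{app:questions}.

\subsection{Outline and interpretation}

The proof has three ingredients.

The first is a finite-size criterion.
The Simon--Lieb inequality \cite{Simon,Lieb,BFS} gives exponential decay as soon as its kernel has total mass less than one in some finite set.
For the free field this kernel is the harmonic measure and has mass exactly one.
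An even convex interaction can only lower the mass of the kernel, and the loss is controlled from below by the loss of variance of the field.
It is therefore enough that the interaction has a nontrivial continuum limit in one disc. Its size does not matter.

The second ingredient gives the particle spectrum.
The Hamiltonian is the Dirichlet form of the time-zero field, whose law is log-concave.
By the Lebowitz inequality, even excitations cost energy at least $2m$ \cite{Spencer,Feldman}.
The gradient of an odd function is even, and Bochner's formula transfers the bound $2m$ to odd functions whose gradient has mean zero.
This leaves room for only one state of each momentum below $2m$.
This way of using Bochner's formula comes from convex geometry \cite{CFM,BK};
what we add is its combination with the Lebowitz inequality and the transfer operator.

The third ingredient identifies the local limit for $b>1$.
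Biskup and Louidor \cite{BL1,BL2} showed that each of the two exponentials converges to a stable random measure driven by the critical GMC.
We use the FKG inequality to show that the two decouple given the macroscopic field.
Integrating out the stable randomness then leaves the critical interaction.

The first two ingredients are in Section~\ref{sec:lattice} and the third is in Section~\ref{sec:local}.
They are combined in Section~\ref{sec:proofs}.
As in \cite{ABBD}, we rely on the recent extension of the Ding--Song--Sun inequality to continuous spins \cite{DSS,ABBD-DSS,Ho}.

\subsection{Notation}

We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of $N$ and of the volume, and $A\sim B$ if $A/B\to1$.
The entropy is $\ent_\nu(F)=\nu(F\log F)-\nu(F)\log\nu(F)$.
The first coordinate is time, $\Theta$ is the reflection $x_1\mapsto-x_1$, and $\tau_t$ is translation by $t$ in time.
The lattice approximation of $D$ is $D^N=\{x\in\Z^2:\operatorname{dist}_\infty(x/N,D^c)>1/N\}$.
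We define $f_N:\Z^2\to\R$ by $\varphi^N(f)=(\varphi,f_N)$. Then
\begin{equation} \label{e:fN}
  \|f_N\|_{\ell^1}\leq\|f\|_{L^1},\qquad\|f_N\|_{\ell^2}\leq N^{-1}\|f\|_{L^2},\qquad\|f_N\|_{\ell^\infty}\leq N^{-2}\|f\|_{L^\infty}.
\end{equation}

\section{Estimates for the lattice model}
\label{sec:lattice}

In this section $b$ and $\lambda$ are arbitrary, and $m=m_\lat(b,\lambda)$. Let
\begin{equation}
  G_\Lambda(x,y)=\avg{\varphi_x\varphi_y}_\Lambda,\qquad\chi_\Lambda=\sup_x\sum_yG_\Lambda(x,y),
\end{equation}
and omit the index when $\Lambda=\Z^2$. For finite $B\subset\Z^2$, let $C_B=(-\Delta_B)^{-1}$ be the Dirichlet Green function.
If $\Lambda$ is a torus, then $|x-y|$ is the torus distance, and $B\subset\Lambda$ means that $B$ and its outer boundary embed in $\Lambda$.
We prove the following propositions.

\begin{proposition} \label{prop:criterion}
Let $N\geq12$, $\delta>0$ and $B\subset\{x\in\Z^2:|x|\leq N/8\}$. Suppose that
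\begin{equation} \label{e:deficit}
  \sum_{x,y\in B}\big(C_B(x,y)-G_B(x,y)\big)\geq\delta N^4.
\end{equation}
Then there are $\kappa,C>0$, depending only on $\delta$, such that for every $\Lambda\subset\Z^2$ and every torus $\Lambda$ of side at least $N$,
\begin{equation} \label{e:decay}
  \sup_x\sum_yG_\Lambda(x,y)\,e^{\kappa|x-y|/N}\leq CN^2.
\end{equation}
\end{proposition}

\begin{proposition} \label{prop:boundary}
If $B\subset\Lambda$ is finite and $f\geq0$ is supported in $B$, then
\begin{equation}
  0\leq\log\avg{e^{(\varphi,f)}}_\Lambda-\log\avg{e^{(\varphi,f)}}_B\leq\frac12\|f\|_{\ell^1}\sup_{z\in\Lambda\setminus B}G_\Lambda f(z).
\end{equation}
\end{proposition}

\begin{proposition} \label{prop:LSI}
For every finite volume, $\ent_\Lambda(F^2)\leq2e\chi_\Lambda\sum_x\avg{(\partial_xF)^2}_\Lambda$.
\end{proposition}

\begin{proposition} \label{prop:weight}
The limit \eqref{e:mlat} exists in $(0,\infty)$, the sequence $e^{mt}g(t)$, $t\geq0$, is nonincreasing, and
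\begin{equation} \label{e:weight}
  g(t)\geq s\,e^{-m(s+t)}\qquad\text{for all integers }s\geq1,\ t\geq0.
\end{equation}
\end{proposition}

\begin{proposition} \label{prop:upper}
Let $F$ be a bounded Lipschitz function of finitely many $\varphi_x$ with $x_1\geq0$.
In the volume $\Z^2$, set $c(k)=\cov(\Theta F,\tau_kF)$ and $u(x)=\cov(\varphi_x,F)$. Then
\begin{equation} \label{e:lower-gap}
  0\leq c(k)\leq e^{-mk}c(0)\quad(k\geq 0),\qquad\sum_{s\in\Z}u(0,s)^2\leq g(0)c(0),
\end{equation}
and
\begin{equation} \label{e:upper}
  \sum_{k\geq1}c(2k)\leq\frac{c(0)}{1-e^{-4m}}+\sum_{s\in\Z}u(0,s)^2.
\end{equation}
\end{proposition}

\subsection{Correlation inequalities}

Let $\Lambda$ be finite, and let $\avg{\cdot}_\Lambda^h$ be the measure \eqref{e:lattice} tilted by $e^{(h,\varphi)}$.
For a multiset $A$ of sites, write $\varphi_A=\prod_{x\in A}\varphi_x$. We use the following known facts.

\smallskip\noindent
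\emph{Griffiths inequalities} \cite[Chapter~4]{GJ}.
At $h=0$ one has $\avg{\varphi_A}_\Lambda\geq0$ and $\cov_\Lambda(\varphi_A,\varphi_{A'})\geq0$.
Thus moments increase with the volume and decrease when a mass term is added.

\smallskip\noindent
\emph{FKG inequality} \cite[Chapter~4]{GJ}.
For every $h$, increasing functions are positively correlated. This implies \cite{Newman}
\begin{equation} \label{e:newman}
  |\cov_\Lambda(F,F')|\leq\sum_{x,y}\|\partial_xF\|_\infty\|\partial_yF'\|_\infty\,G_\Lambda(x,y).
\end{equation}

\smallskip\noindent
\emph{Lebowitz inequality} \cite{EMN,Syl}.
Since $V$ is even and $V'$ is convex on $[0,\infty)$, two independent copies $\varphi,\varphi'$ of the field at $h=0$ satisfy
\begin{equation} \label{e:lebowitz}
  \cov\big((\varphi+\varphi')_A,(\varphi-\varphi')_{A'}\big)\leq0.
\end{equation}

\smallskip\noindent
\emph{Ding--Song--Sun inequality} \cite{DSS,ABBD-DSS,Ho}.
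Under the same conditions on $V$, which allow an additional mass term,
\begin{equation} \label{e:DSS}
  \avg{\varphi_x}_\Lambda^{h+h'}+\avg{\varphi_x}_\Lambda^{h-h'}\leq2\avg{\varphi_x}_\Lambda^{h}
  \qquad(h\in[0,\infty)^\Lambda,\ h'\in\R^\Lambda).
\end{equation}
Equality holds at $h=0$. Differentiating there, and using FKG for the lower bound, gives
\begin{equation} \label{e:DSS-cov}
  0\leq\cov_\Lambda^{h'}(\varphi_x,\varphi_y)\leq G_\Lambda(x,y).
\end{equation}
Every tilt therefore has covariance matrix of norm at most $\chi_\Lambda$, and
\begin{equation} \label{e:subgauss}
  \avg{e^{(\varphi,f)}}_\Lambda\leq e^{\frac12\chi_\Lambda\|f\|_{\ell^2}^2}.
\end{equation}

\smallskip\noindent
\emph{Log-concavity} \cite{BrLi}.
Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem).
If $\He W\geq A>0$ for a constant matrix $A$, then the probability measure proportional to $e^{-W}$ satisfies the Brascamp--Lieb inequality
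$\var F\leq\E(\nabla F,A^{-1}\nabla F)$. In particular, as quadratic forms,
\begin{equation} \label{e:BL}
  G_\Lambda\leq(-\Delta_\Lambda+V''(0))^{-1}.
\end{equation}

\smallskip
Finally, integration by parts gives the matrix identity
\begin{equation} \label{e:SD}
  G_\Lambda(-\Delta_\Lambda)+k_\Lambda={\rm id},\qquad k_\Lambda(x,y)=\avg{\varphi_xV'(\varphi_y)}_\Lambda .
\end{equation}
By the first Griffiths inequality, $k_\Lambda\geq V''(0)G_\Lambda\geq0$ entrywise.
Hence \eqref{e:BL} also holds entrywise.
Together with \eqref{e:subgauss} and monotonicity in the volume, this shows that the measures on infinite subsets of $\Z^2$ are well defined.
It also shows that $\avg{\cdot}_{\Z^2}$ has all lattice symmetries and that $G$ decays exponentially, at a rate depending on $\lambda$.
The bounds \eqref{e:newman}, \eqref{e:lebowitz}, \eqref{e:subgauss} and \eqref{e:BL} extend to infinite volumes.

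\subsection{Finite-size estimates: Proof of Propositions~\ref{prop:criterion} and~\ref{prop:boundary}}

For $x\in B$ and $z\notin B$, define
\begin{equation}
  K_B(x,z)=\sum_{y\in B:\,y\sim z}G_B(x,y).
\end{equation}
For finite $B$, summing a row of \eqref{e:SD} gives
\begin{equation} \label{e:Kmass}
  \sum_zK_B(x,z)=1-\sum_{y\in B}k_B(x,y)\leq1.
\end{equation}
We need the Simon--Lieb inequality also in the presence of an external field.

\begin{lemma} \label{lem:SL}
Let $\Lambda$ be finite, $x\in B\subset\Lambda$ and $h\geq0$. Then
\begin{equation} \label{e:SL-mag}
  \avg{\varphi_x}_\Lambda^h\leq\avg{\varphi_x}_B^h+\sum_{z\in\Lambda\setminus B}K_B(x,z)\avg{\varphi_z}_\Lambda^h .
\end{equation}
Moreover, for finite or infinite $B\subset\Lambda$ and all $y\in\Lambda$,
\begin{equation} \label{e:SL}
  G_\Lambda(x,y)\leq G_B(x,y)+\sum_{z\in\Lambda\setminus B}K_B(x,z)G_\Lambda(z,y).
\end{equation}
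\end{lemma}

\begin{proof}
Given $\xi=\varphi|_{\Lambda\setminus B}$, the field in $B$ has law $\avg{\cdot}_B^{h+J\xi}$,
where $(J\xi)_y=\sum_{z\in\Lambda\setminus B:\,z\sim y}\xi_z$. By \eqref{e:DSS-cov}, the function
\[
  \Psi(\xi)=\avg{\varphi_x}_B^{h+J\xi}-\sum_zK_B(x,z)\xi_z
\]
is decreasing. Using FKG, then the symmetry $\xi\mapsto-\xi$, and then \eqref{e:DSS},
\[
  \avg{\Psi}_\Lambda^h\leq\avg{\Psi}_\Lambda^0
  =\frac12\Big\langle\avg{\varphi_x}_B^{h+J\xi}+\avg{\varphi_x}_B^{h-J\xi}\Big\rangle_\Lambda^0\leq\avg{\varphi_x}_B^h .
\]
This is \eqref{e:SL-mag}. Differentiation in $h_y$ at $h=0$ gives \eqref{e:SL} in finite volume.
The infinite case follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
By \eqref{e:SD}, $C_B-G_B=k_BC_B$.
We have $|B|\leq N^2$, and $\sum_yC_B(x,y)\leq N^2$ by the exit time bound for simple random walk. Hence \eqref{e:deficit} implies
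\[
  \delta N^4\leq N^4\max_{x\in B}\sum_yk_B(x,y).
\]
Translate $B$ so that the maximum is attained at $0$.
Then $\sum_zK_B(0,z)\leq1-\delta$ by \eqref{e:Kmass}, and $B$ and its outer boundary lie in $\{|z|\leq N/3\}$.

By monotonicity we may assume that $\Lambda$ is $\Z^2$ or a torus, so that $G_\Lambda$ is translation invariant.
Let $\kappa=\delta/2$ and $w(y)=e^{\kappa\min\{|y|,r\}/N}$.
The sum $S=\sum_yG_\Lambda(0,y)w(y)$ is finite.
Since $w(y)\leq e^\kappa w(y-z)$ for $|z|\leq N$, the inequality \eqref{e:SL} gives
\[
  S\leq e^\kappa N^2+(1-\delta)e^\kappa S\leq e^\kappa N^2+e^{-\delta/2}S .
\]
Solve for $S$ and let $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
We may assume that $\Lambda$ is finite. The lower bound is monotonicity of moments.
By \eqref{e:DSS-cov}, $0\leq\avg{\varphi_z}_\Lambda^{sf}\leq sG_\Lambda f(z)$ for $s\geq0$.
Thus \eqref{e:SL-mag} and \eqref{e:Kmass} give
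\[
  \avg{(\varphi,f)}_\Lambda^{sf}-\avg{(\varphi,f)}_B^{sf}\leq s\|f\|_{\ell^1}\sup_{z\in\Lambda\setminus B}G_\Lambda f(z).
\]
Integrate over $s\in[0,1]$.
\end{proof}

\subsection{Log-Sobolev inequality: Proof of Proposition~\ref{prop:LSI}}

The idea of deducing a log-Sobolev inequality from \eqref{e:DSS-cov} is due to Bauerschmidt and Dagallier \cite{BD}.
We follow the stochastic localization argument of Chen and Eldan \cite{CE}, which gives the stated constant.

\begin{proof}[Proof of Proposition~\ref{prop:LSI}]
Let $X$ have law $\nu_0=\avg{\cdot}_\Lambda$, and let $W$ be an independent Brownian motion in $\R^\Lambda$.
Put $h_t=tX+W_t$. The conditional law of $X$ given $(h_s)_{s\leq t}$ is
$\nu_t\propto e^{(h_t,\varphi)-t|\varphi|^2/2}\nu_0$.
For smooth $F$ bounded above and away from zero, $F_t=\nu_t(F)$ is a continuous martingale
with quadratic variation $|\cov_{\nu_t}(F,\varphi)|^2\,dt$.

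By \eqref{e:DSS-cov} and the Griffiths inequality, every linear tilt of $\nu_t$ has covariance at most $\chi_\Lambda$.
The entropy inequality therefore gives, for all $v\in\R^\Lambda$,
\[
  (v,\cov_{\nu_t}(F,\varphi))\leq\ent_{\nu_t}(F)+F_t\log\nu_t\big(e^{(v,\varphi-\nu_t(\varphi))}\big)
  \leq\ent_{\nu_t}(F)+\tfrac12\chi_\Lambda F_t|v|^2.
\]
Optimizing over $v$ gives $|\cov_{\nu_t}(F,\varphi)|^2\leq2\chi_\Lambda F_t\ent_{\nu_t}(F)$. By It\^o's formula,
\[
  \frac{d}{dt}\E\ent_{\nu_t}(F)=-\frac12\,\E\frac{|\cov_{\nu_t}(F,\varphi)|^2}{F_t}\geq-\chi_\Lambda\E\ent_{\nu_t}(F).
\]
The action of $\nu_t$ has Hessian at least $t$, so $\ent_{\nu_t}(F)\leq(2/t)\nu_t(|\nabla\sqrt F|^2)$ by the Bakry--\'Emery criterion.
Taking $t=1/\chi_\Lambda$ gives $\ent_{\nu_0}(F)\leq2e\chi_\Lambda\nu_0(|\nabla\sqrt F|^2)$.
The general case follows by approximation.
\end{proof}

\subsection{Transfer operator: Proof of Proposition~\ref{prop:weight}}

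Let $I\subset\Z$ be a finite interval. For $\xi,\xi'\in\R^I$ set
\[
  T(\xi,\xi')=e^{-\frac12W(\xi)-\frac12|\xi-\xi'|^2-\frac12W(\xi')},\qquad
  W(\xi)=\frac12(\xi,-\Delta_I\xi)+\sum_{s\in I}V(\xi_s),
\]
where $\Delta_I$ is the one-dimensional Dirichlet Laplacian.
The operator $T$ on $L^2(\R^I)$ is compact and strictly positive definite, and its kernel is positive.
Its top eigenvalue is therefore simple, with a normalized eigenfunction $\omega$ that is smooth, even and positive.
Since $\omega$ is a limit of multiples of $T^n1$, it is log-concave by Pr\'ekopa's theorem.

Under $\avg{\cdot}_{\Z\times I}$, the columns $\varphi_{(t,\cdot)}$ form a stationary reversible Markov chain.
Its invariant law and transition kernel are
\begin{equation} \label{e:P}
  \pi(d\xi)=\omega(\xi)^2d\xi,\qquad
  P(\xi,d\xi')\propto e^{(\xi,\xi')-\frac12|\xi'|^2}e^{-\frac12W(\xi')}\omega(\xi')\,d\xi'.
\end{equation}
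The operator $P$ on $L^2(\pi)$ is unitarily equivalent to $T/\|T\|$ and commutes with $\xi\mapsto-\xi$.
We write $(\cdot,\cdot)_\pi$ and $\|\cdot\|_\pi$ for the inner product and norm of $L^2(\pi)$.

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Taking $0\in I$, we get $g(t)\geq(\xi_0,P^t\xi_0)_\pi>0$.
For an interval $I'\subset I$ and $\psi=\sum_{s\in I'}\xi_s$, the sequence $|I'|^{-1}(\psi,P^t\psi)_\pi$ is log-convex in $t\geq0$.
It tends to $g(t)$ as first $I\uparrow\Z$ and then $I'\uparrow\Z$.
Hence $g(t+1)/g(t)$ increases to a limit $e^{-m}$, and $m>0$ because $G$ decays exponentially.
This proves the first two claims.

Let $B=\{x:|x_1|<r\}$ and $g_r(t)=\sum_sG_B(0,(t,s))$.
Summing \eqref{e:SL} over $y$ with $y_1=t\geq r$ gives
\[
  g(t)\leq g_r(r-1)\big(g(t-r)+g(t+r)\big).
\]
Divide by $g(t)$ and let $t\to\infty$ to get $2g_r(r-1)\cosh(mr)\geq1$.
By \eqref{e:SD} and monotone convergence, $G_B(0,\cdot)$ is subharmonic on $B\setminus\{0\}$.
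Thus $g_r$ is convex on $\{0,\dots,r\}$. Since $g_r(r)=0$, for $1\leq s\leq r$ we obtain
\[
  g(r-s)\geq g_r(r-s)\geq s\,g_r(r-1)\geq\frac{s}{2\cosh(mr)}.
\]
Letting $r\to\infty$ gives $\lim_te^{mt}g(t)\geq se^{-ms}$, and \eqref{e:weight} follows by monotonicity.
\end{proof}

\subsection{Upper gap: Proof of Proposition~\ref{prop:upper}}

The first lemma is the classical absence of even bound states \cite{Spencer,Feldman}.

\begin{lemma} \label{lem:even}
Let $\psi\in L^2(\pi)$ have mean zero. Then $\|P\psi\|_\pi\leq e^{-m}\|\psi\|_\pi$.
If $\psi$ is also even, then $\|P\psi\|_\pi\leq e^{-2m}\|\psi\|_\pi$.
\end{lemma}

\begin{proof}
If $\psi$ is Lipschitz, then $(\psi,P^t\psi)_\pi=O(g(t))=O(e^{-mt})$ by \eqref{e:newman}.
So $\psi$ lies in the spectral subspace of $P$ for $[0,e^{-m}]$. The first claim follows by density.

Let $A$ be a multiset of even size in $\{0\}\times I$, and let $A'$ be its translate by $t$ in time.
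Expanding \eqref{e:lebowitz} gives
\[
  \sum(-1)^{|A_2'|}\Big[\avg{\varphi_{A_1}\varphi_{A_1'}}\avg{\varphi_{A_2}\varphi_{A_2'}}
  -\avg{\varphi_{A_1}}\avg{\varphi_{A_1'}}\avg{\varphi_{A_2}}\avg{\varphi_{A_2'}}\Big]\leq0,
\]
where the expectations are in $\Z\times I$ and the sum is over splittings $A=A_1\sqcup A_2$ and $A'=A_1'\sqcup A_2'$.
Terms in which $|A_1|$ and $|A_1'|$ have different parity vanish.
Terms in which both are even are nonnegative by the Griffiths inequalities, and one of them is $\cov(\varphi_A,\varphi_{A'})$.
Therefore
\[
  \cov(\varphi_A,\varphi_{A'})\leq\sum_{|A_1|,|A_1'|\text{ odd}}\avg{\varphi_{A_1}\varphi_{A_1'}}\avg{\varphi_{A_2}\varphi_{A_2'}}=O(e^{-2mt}),
\]
by the first claim applied to odd monomials.
So $\xi_A-\pi(\xi_A)$ lies in the spectral subspace for $[0,e^{-2m}]$.
Since $\pi$ has Gaussian tails, these functions span a dense subspace of the even functions of mean zero.
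\end{proof}

The next lemma compares $P$ with the Dirichlet form of $\pi$.

\begin{lemma} \label{lem:forms}
For $v\in H^1(\pi)$ and $w\in L^2(\pi)$,
\begin{equation} \label{e:forms}
  (v,(1-P^2)v)_\pi\leq\pi(|\nabla v|^2),\qquad\pi(|\nabla Pw|^2)\leq(w,(1-P^2)w)_\pi .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $v$ and $w$ smooth with compact support.
By \eqref{e:P} and the Brascamp--Lieb inequality, each $P(\xi,\cdot)$ satisfies the Poincar\'e inequality with constant $1$.
Thus $P(v^2)-(Pv)^2\leq P|\nabla v|^2$.
In particular, the covariance matrix of $P(\xi,\cdot)$ is at most the identity.
Since $\nabla Pw(\xi)=\cov_{P(\xi,\cdot)}(w,\xi')$, the Cauchy--Schwarz inequality gives $|\nabla Pw|^2\leq P(w^2)-(Pw)^2$.
Integrate both bounds with respect to $\pi$.
\end{proof}

\begin{lemma} \label{lem:bochner}
Let $\eta=1-e^{-4m}$. For every real $\psi\in L^2(\pi)$ of mean zero,
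\begin{equation} \label{e:bochner}
  \sum_{k\geq1}\|P^k\psi\|_\pi^2\leq\frac1\eta\|\psi\|_\pi^2+\sum_{s\in I}(\xi_s,\psi)_\pi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Both sides are additive over the even and odd parts of $\psi$.
For even $\psi$ the claim follows from Lemma~\ref{lem:even}, so let $\psi$ be odd.

Let $L\geq0$ be the self-adjoint operator on $L^2(\pi)$ with quadratic form $\pi(|\nabla v|^2)$.
It commutes with $\xi\mapsto-\xi$, and $C_c^\infty(\R^I)$ is a core for it because $\pi$ has a smooth positive density.
By Lemmas~\ref{lem:even} and~\ref{lem:forms}, $L$ is invertible on functions of mean zero, and
\begin{equation} \label{e:even-poincare}
  \pi(|\nabla v|^2)\geq\eta\var_\pi(v)\qquad\text{for even }v .
\end{equation}
Now let $v\in C_c^\infty$ be odd, so that each $\partial_sv$ is even.
Since $\pi$ is log-concave, Bochner's formula and \eqref{e:even-poincare} give
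\[
  \|Lv\|_\pi^2\geq\sum_s\pi(|\nabla\partial_sv|^2)\geq\eta\sum_s\var_\pi(\partial_sv)
  =\eta\Big[(v,Lv)_\pi-\sum_s(\xi_s,Lv)_\pi^2\Big].
\]
In the last step we used $\pi(\partial_sv)=(\xi_s,Lv)_\pi$.
The resulting inequality extends to all odd $v$ in the domain of $L$.
With $v=L^{-1}\psi$, it says that $(\psi,L^{-1}\psi)_\pi$ is at most the right-hand side of \eqref{e:bochner}.

On the other hand, for any $w\in L^2(\pi)$, the variational formula for $L^{-1}$ and \eqref{e:forms} give
\[
  (\psi,L^{-1}\psi)_\pi\geq2(\psi,Pw)_\pi-\pi(|\nabla Pw|^2)\geq2(P\psi,w)_\pi-(w,(1-P^2)w)_\pi .
\]
For $w=(1-P^2)^{-1}P\psi$, the last expression equals the left-hand side of \eqref{e:bochner}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
First replace $\Z^2$ by a strip $\Z\times I$ containing the sites on which $F$ depends.
Let $\psi(\xi)$ be the conditional expectation of $F-\avg F_{\Z\times I}$ given $\varphi_{(0,\cdot)}=\xi$.
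By the Markov property, $c(k)=(\psi,P^k\psi)_\pi$ and $u(0,s)=(\xi_s,\psi)_\pi$.
The first bound in \eqref{e:lower-gap} is then Lemma~\ref{lem:even}.
The second holds because the covariance matrix of $\pi$ has row sums at most $g(0)$.
The bound \eqref{e:upper} is Lemma~\ref{lem:bochner}.

Now let $I\uparrow\Z$. Each $c(k)$ and $u(x)$ converges, and $|u(x)|\leq\sum_yG(x,y)\|\partial_yF\|_\infty$ by \eqref{e:newman}.
We use Fatou's lemma for the sum over $k$ and dominated convergence for the sum over $s$.
\end{proof}

\section{Continuum limit in a disc}
\label{sec:local}

In this section we prove the following proposition, where $\bar b$, $\theta$ and $\bar\mu=c_b\mu^\theta$ are as in Theorem~\ref{thm:lattice}.

\begin{proposition} \label{prop:local}
Let $b>0$, $N\to\infty$ and $\lambda/a_b(N)\to\mu$. For every disc $D$ and $f\in C_c(D)$,
\begin{equation}
  \avg{e^{\varphi^N(f)}}_{D^N}\to\nu_D^{\bar b,\bar\mu}(e^{\varphi(f)}).
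\end{equation}
\end{proposition}

Let $\Eg_{D^N}$ denote the expectation of the lattice free field with covariance $C_{D^N}$. Define
\begin{equation}
  X_N^\pm=a_b(N)\sum_{x\in D^N}e^{\pm\alpha\varphi_x}\delta_{x/N},
\end{equation}
and abbreviate $M^\pm=M_{\bar b}^\pm$. Note that $\theta\alpha=\sqrt{8\pi}\,\bar b$.

\subsection{A single exponential}

The first lemma restates known results in a form that is the same for all $b$.

\begin{lemma} \label{lem:single}
There is $c_b\in(0,\infty)$ such that, for every bounded open convex $D$ and every nonnegative $k\in C_c(D)$,
\begin{equation} \label{e:single}
  \Eg_{D^N}\big[e^{-X_N^\pm(k)}\big]\to\Eg_D\big[e^{-c_bM^\pm(k^\theta)}\big].
\end{equation}
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the sign $+$.

Let $b>1$. By \cite[Theorem~2.6]{BL1}, $X_N^+$ converges in law to $c\sum_iq_i\delta_{x_i}$, where $c$ depends only on $b$.
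Here, given a random measure $Z^D$, the points $(x_i,q_i)$ form a Poisson process with intensity $Z^D(dx)\otimes q^{-1-\theta}dq$.
The measure $Z^D$ has the law of $M_1^+$ times a universal constant; see \cite{BL2} and \cite[Theorem~10.30]{Bis}.
Since $\int_0^\infty(1-e^{-qt})q^{-1-\theta}dq$ is a constant multiple of $t^\theta$, this gives \eqref{e:single}.

For $b\leq1$ the claim is that $X_N^+\to c_bM_b^+$ in law; see \cite[Theorems~5.12 and~5.13]{RV}.
It also follows from \cite[Theorem~1.1]{JS}, which states the following.
Consider two sequences of H\"older-regular Gaussian fields on a compact set.
Suppose that the difference of their covariances is uniformly bounded, and tends to zero uniformly away from the diagonal.
Form their normalized exponentials with respect to the same reference measures.
If one sequence converges in law to a nonatomic measure, then the other has the same limit.

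We apply this to $\alpha\varphi^N$ and $\alpha\varphi_{1/N}$ on a compact subset of $D$.
Let $r_D$ be the conformal radius, and take the reference measure $N^2a_b(N)(Nr_D(x))^{2b^2}dx$.
By the standard Green function asymptotics \cite[Lecture~1]{Bis}, both covariances equal $-4b^2\log\max\{|x-y|,1/N\}+O(1)$,
and both converge to $\alpha^2C_D$ off the diagonal.
The variances are $4b^2(\log(Nr_D(x))+c_0+o(1))$ and $4b^2\log(Nr_D(x))$, with $c_0$ universal.
To make $\varphi^N$ H\"older-regular, interpolate it in a layer around the cell boundaries, so thin that its reference measure tends to zero.
The claim follows with $c_b=e^{2b^2c_0}$.
\end{proof}

\begin{lemma} \label{lem:null}
Let $E\subset\overline D$ be a closed Lebesgue null set, and let $E_\epsilon$ be its $\epsilon$-neighborhood.
Then $X_N^\pm(E_\epsilon)\to0$ in probability as first $N\to\infty$ and then $\epsilon\to0$.
\end{lemma}

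\begin{proof}
Let $\tilde D$ be a disc containing $\overline D$, and let $\tilde X_N^+$ and $\tilde M^+$ be the associated measures.
By the Markov property, the free field in $\tilde D^N$ has the law of both $\varphi+\psi$ and $\varphi-\psi$,
where $\varphi$ is the free field in $D^N$ and $\psi$ is an independent centered Gaussian field.
Since $2e^{\alpha\varphi}\leq e^{\alpha(\varphi+\psi)}+e^{\alpha(\varphi-\psi)}$,
\[
  \mathbb P\big(X_N^+(E_\epsilon)>t\big)\leq2\,\mathbb P\big(\tilde X_N^+(E_\epsilon)>t\big).
\]
Apply Lemma~\ref{lem:single} in $\tilde D$, with $1_{E_\epsilon}\leq k\leq1_{E_{2\epsilon}}$, and use that $\tilde M^+(E)=0$ almost surely.
\end{proof}

\subsection{Decoupling of the two exponentials: Proof of Proposition~\ref{prop:local}}

\begin{lemma} \label{lem:joint}
For every disc $D$ and all nonnegative $k_+,k_-\in C(\overline D)$,
\begin{equation} \label{e:joint}
  \Eg_{D^N}\big[e^{-X_N^+(k_+)-X_N^-(k_-)}\big]\to\Eg_D\big[e^{-c_bM^+(k_+^\theta)-c_bM^-(k_-^\theta)}\big].
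\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ range over the nonempty intersections of $D$ with the open dyadic squares of side $2^{-j}$.
By the Markov property, $\varphi=\psi+\sum_Q\varphi^Q$ with independent terms.
Here $\varphi^Q$ is a free field in $Q$ and $\psi$ is harmonic in each $Q$.
The $\sigma$-algebras $\cF_j=\sigma(\psi)$ increase with $j$.
They generate $\sigma(\varphi)$, because $\sum_Q\varphi^Q(f)$ has variance $O(4^{-j}\|f\|_{L^2}^2)$. Set
\[
  q_Q^\pm=\Eg_D\big[1-e^{-c_bM^\pm(k_\pm^\theta1_Q)}\,\big|\,\cF_j\big].
\]
Let $\mathcal L_N$ be the left-hand side of \eqref{e:joint}. We first show that, for each $j$,
\begin{equation} \label{e:decouple}
  \limsup_{N\to\infty}\Big|\mathcal L_N-\Eg_D\prod_Q(1-q_Q^+)(1-q_Q^-)\Big|\leq\Eg_D\min\Big\{1,\sum_Qq_Q^+q_Q^-\Big\}.
\end{equation}
By Lemma~\ref{lem:null} and monotone convergence, we may assume for this step that $k_\pm$ vanish near $\bigcup_Q\partial Q$.

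The sets $Q^N$ are disjoint and pairwise nonadjacent.
So the lattice field has an analogous decomposition, with a part $\psi_N$ that is discrete harmonic in each $Q^N$.
Let $A_Q^\pm=e^{-X_N^\pm(k_\pm1_Q)}$ and $q_{N,Q}^\pm=1-\Eg_{D^N}[A_Q^\pm|\psi_N]$.
Given $\psi_N$, the pairs $(A_Q^+,A_Q^-)$ are independent, and
\begin{equation}
  1-q_{N,Q}^+-q_{N,Q}^-\leq\Eg_{D^N}[A_Q^+A_Q^-|\psi_N]\leq(1-q_{N,Q}^+)(1-q_{N,Q}^-).
\end{equation}
The lower bound holds because $(1-A_Q^+)(1-A_Q^-)\geq0$.
The upper bound is the FKG inequality, since $A_Q^+$ is decreasing and $A_Q^-$ is increasing.
The two bounds differ by $q_{N,Q}^+q_{N,Q}^-$.
Taking the product over $Q$ gives \eqref{e:decouple} at finite $N$, with $q_{N,Q}^\pm$ in place of $q_Q^\pm$.

The fields $\psi_N$ converge in law to $\psi$, uniformly on compact subsets of $\bigcup_QQ$ \cite[Lecture~4]{Bis}.
On $Q$, the measure $M^\pm$ is $e^{\pm\theta\alpha\psi}$ times the GMC of $\varphi^Q$.
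Apply Lemma~\ref{lem:single} in $Q$ with the test function $k_\pm e^{\pm\alpha\psi}$.
By monotonicity, \eqref{e:single} is unaffected if the test function is multiplied by $1+o(1)$.
Hence the $q_{N,Q}^\pm$ converge jointly in law to the $q_Q^\pm$, and \eqref{e:decouple} follows.

Now let $j\to\infty$. By conditional independence and martingale convergence, almost surely
\[
  \prod_Q(1-q_Q^\pm)=\Eg_D\big[e^{-c_bM^\pm(k_\pm^\theta)}\,\big|\,\cF_j\big]\to e^{-c_bM^\pm(k_\pm^\theta)}>0.
\]
In particular, $\sum_Qq_Q^-\leq-\log\prod_Q(1-q_Q^-)$ is almost surely bounded in $j$. Since $M^+$ is finite and nonatomic,
\[
  \Eg_D\max_Qq_Q^+\leq\Eg_D\big[1-e^{-c_b\max_QM^+(k_+^\theta1_Q)}\big]\to0.
\]
So the right-hand side of \eqref{e:decouple} tends to zero, which proves \eqref{e:joint}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $v_N=C_{D^N}f_N$ and $v=C_Df$. Then $v_N(x)-v(x/N)\to0$ uniformly on $D^N$.
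By the Cameron--Martin formula and Lemma~\ref{lem:joint} with $k_\pm=\mu e^{\pm\alpha v}$,
\begin{align*}
  \Eg_{D^N}\big[e^{\varphi^N(f)-\sum_xV(\varphi_x)}\big]
  &=e^{\frac12(f_N,v_N)}\,\Eg_{D^N}\big[e^{-\sum_xV(\varphi_x+v_N(x))}\big]\\
  &\to e^{\frac12(f,v)}\,\Eg_D\big[e^{-\bar\mu M^+(e^{\theta\alpha v})-\bar\mu M^-(e^{-\theta\alpha v})}\big].
\end{align*}
Factors $1+o(1)$ in the test functions are again removed by monotonicity.
By the continuum Cameron--Martin formula, the limit equals $\Eg_D[e^{\varphi(f)-\bar\mu M^+(D)-\bar\mu M^-(D)}]$.
Divide by the same expression for $f=0$.
\end{proof}

\section{Proof of main results}
\label{sec:proofs}

To treat the limits $N\to\infty$ and $b\uparrow1$ together, we allow all lattice parameters to vary.

\begin{definition}
Let $b\in(0,1]$ and $\mu>0$. A sequence of lattice parameters $(N_n,b_n,\lambda_n)$ with $N=N_n\to\infty$
\emph{approximates} $(b,\mu)$ if, for all rational $R>0$ and $f\in C_c(\D_R)$,
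\begin{equation} \label{e:approx}
  \avg{e^{\varphi^N(f)}}_{\D_R^N}\to\nu_{\D_R}^{b,\mu}(e^{\varphi(f)}).
\end{equation}
\end{definition}

By Proposition~\ref{prop:local}, the parameters in Theorem~\ref{thm:lattice} approximate $(\bar b,\bar\mu)$.
In particular, every $(b,\mu)$ with $b\leq1$ is approximated by $(N,b,\mu a_b(N)/c_b)$,
and for this sequence \eqref{e:approx} holds for all real $R$.
In Sections~\ref{sec:decay}--\ref{sec:spectrum} we fix an arbitrary sequence approximating $(b,\mu)$.
Lattice quantities carry an index $n$ when needed.

\subsection{Massive correlation decay}
\label{sec:decay}

\begin{lemma} \label{lem:decay}
The bound \eqref{e:decay} holds for all large $n$, with $\kappa$ and $C$ independent of $n$.
\end{lemma}

\begin{proof}
Let $D=\D_{1/8}$ and $B=D^N$. Fix a nonzero $f\in C_c^\infty(D)$ with $0\leq f\leq1$.
Let $Y=\varphi(f)$, $\sigma^2=(f,C_Df)$ and $v=C_Df/\sigma^2$, so that $v>0$ on $D$.
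Under the free field, $\varphi=Yv+\varphi^\perp$ with $\varphi^\perp$ independent of $Y$.
Under $\nu_D^{b,\mu}$, the law of $Y$ therefore has density
\[
  w(y)\propto\Eg_D\exp\big[-\mu M_\perp^+(e^{\alpha yv})-\mu M_\perp^-(e^{-\alpha yv})\big]
\]
with respect to $\mathcal N(0,\sigma^2)$, where $M_\perp^\pm$ are the GMC measures of $\varphi^\perp$.
These measures are finite and nonzero. Hence $w$ is continuous and positive, and $w(y)\to0$ as $|y|\to\infty$.

The corresponding lattice densities $w_n$ are even, and log-concave by Pr\'ekopa's theorem.
So they are nonincreasing in $|y|$.
The law of $\varphi^N(f)$ converges by \eqref{e:approx}, and $(f_N,C_Bf_N)\to\sigma^2$.
Thus $w_n(y)\,dy\to w(y)\,dy$ vaguely, and $w$ is also nonincreasing in $|y|$.
Since $w$ is not constant, $Y^2$ and $w(Y)$ have strictly negative covariance under $\mathcal N(0,\sigma^2)$.
In other words, $\nu_D^{b,\mu}(Y^2)<\sigma^2$.

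The matrix $C_B-G_B$ has nonnegative entries and $0\leq f_N\leq N^{-2}$. Since \eqref{e:approx} implies convergence of moments,
\[
  N^{-4}\sum_{x,y\in B}(C_B-G_B)(x,y)\geq(f_N,(C_B-G_B)f_N)\to\sigma^2-\nu_D^{b,\mu}(Y^2)>0.
\]
Now apply Proposition~\ref{prop:criterion}.
\end{proof}

In particular $\chi_\Lambda\lesssim N^2$, and Proposition~\ref{prop:LSI} gives Theorem~\ref{thm:lattice}(ii).

\subsection{Continuum and infinite-volume limit}

Let $\Lambda_N$ be as in Theorem~\ref{thm:lattice}(i), and let $f\in C_c(\R^2)$ be nonnegative.
If $\supp f\subset\D_{R/2}$, then Proposition~\ref{prop:boundary}, Lemma~\ref{lem:decay} and \eqref{e:fN} give, for large $n$,
\begin{equation}
  0\leq\log\avg{e^{\varphi^N(f)}}_{\Lambda_N}-\log\avg{e^{\varphi^N(f)}}_{\D_R^N}\leq C\|f\|_{L^1}\|f\|_{L^\infty}e^{-\kappa R/3}.
\end{equation}
Together with \eqref{e:approx}, this shows that the following limits exist and agree:
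\begin{equation} \label{e:limits}
  \lim_{n\to\infty}\avg{e^{\varphi^N(f)}}_{\Lambda_N}=\lim_{R\to\infty}\nu_{\D_R}^{b,\mu}(e^{\varphi(f)}).
\end{equation}
The limit on the right exists along real $R$, as one sees by using the sequence $(N,b,\mu a_b(N)/c_b)$.

By \eqref{e:subgauss}, all these Laplace functionals are bounded by $e^{C\|f\|_{L^2}^2}$, for $f$ of any sign.
Writing $f=f_+-f_-$ and applying Vitali's theorem in the coefficients of $f_\pm$, we extend \eqref{e:limits} to all complex $f\in C_c$.
By density it extends to $L^2$.
L\'evy's continuity theorem on $\cS'(\R^2)$ \cite{BDW} now shows that both families converge weakly to the same measure $\nu=\nu^{b,\mu}$.
This proves the convergence in Theorem~\ref{thm:main} and Theorem~\ref{thm:lattice}(i).

The measure $\nu$ inherits invariance under rotations and reflections from the discs.
It inherits translation invariance and reflection positivity from $\Lambda_N=\Z^2$.
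The bound on the Laplace functional gives the analyticity and regularity axioms,
together with the integrability of the two-point function shown below.
By \eqref{e:newman} and \eqref{e:decay}, cylinder functions cluster exponentially, which gives ergodicity.

Finally, \eqref{e:gmc} shows that if $\varphi$ has law $\nu_{\D_R}^{b,\mu}$, then $\varphi(s\,\cdot)$ has law $\nu_{\D_{R/s}}^{b,\mu s^{2+2b^2}}$. Hence
\begin{equation} \label{e:scaling}
  \text{if $\varphi$ has law }\nu^{b,\mu},\text{ then $\varphi(s\,\cdot)$ has law }\nu^{b,\mu s^{2+2b^2}}\qquad(s>0).
\end{equation}

\subsection{Convergence of the mass and log-Sobolev inequality}

From now on the lattice volume is $\Z^2$.
By \eqref{e:decay}, the measures $N^{-2}\sum_yG_n(0,y)\delta_{y/N}$ have uniformly bounded exponential moments.
Any limit point is the covariance kernel $\Gamma$ of $\nu$.
So they converge weakly to $\Gamma$, and $N^{-2}\chi_n\to\hat\Gamma(0)<\infty$.
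By \eqref{e:BL}, $0\leq\hat\Gamma(p)\leq|p|^{-2}$. Thus $\hat\Gamma\in L^2$ and $\Gamma$ is an integrable function.
It is nonzero because, for nonnegative test functions, variances increase with the volume.
The K\"all\'en--Lehmann representation \cite[Section~6.2]{GJ} reads
\begin{equation} \label{e:KL}
  \hat\Gamma(p)=\int\frac{\rho(da)}{|p|^2+a^2},
\end{equation}
where $\rho\neq0$ is a positive measure supported in the spectrum of $\mathsf M$ on $\Omega^\perp$.
Its total mass is $\lim_{|p|\to\infty}|p|^2\hat\Gamma(p)\leq1$. We define
\begin{equation}
  m=m(b,\mu)=\min\supp\rho,\qquad Z=\rho(\{m\}).
\end{equation}
Let $m_n=m_\lat(b_n,\lambda_n)$.

\begin{lemma} \label{lem:mass}
We have $N_nm_n\to m\in(0,\infty)$ and $Z\geq2/e$.
\end{lemma}

\begin{proof}
Project the weak convergence to $\Gamma$ onto the first coordinate. Since $g_n(t)$ is monotone in $t\geq0$, we get
\[
  N^{-1}g_n(\lfloor Nt\rfloor)\to g_\infty(t)=\int\frac{e^{-at}}{2a}\,\rho(da)\in(0,\infty)\qquad(t>0).
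\]
By \eqref{e:decay}, $N_nm_n\geq\kappa$. Let $m_*\in[\kappa,\infty]$ be a limit point of $N_nm_n$.
Proposition~\ref{prop:weight} gives $g_\infty(t)\leq e^{-m_*(t-1)}g_\infty(1)$ for $t>1$.
Hence $m_*<\infty$ and $\supp\rho\subset[m_*,\infty)$.
The bound \eqref{e:weight} with $s=\lceil N/m_*\rceil$ gives $e^{m_*t}g_\infty(t)\geq1/(em_*)$.
As $t\to\infty$, the left-hand side tends to $\rho(\{m_*\})/(2m_*)$.
So $\rho(\{m_*\})\geq2/e$, and in particular $m_*=m$.
\end{proof}

The formula \eqref{e:mass-scaling} follows from \eqref{e:scaling}.
The lemma also proves Theorem~\ref{thm:lattice}(iii).
To obtain \eqref{e:mlat-asymp}, choose $N=N(\lambda)$ with $\lambda/a_b(N)\to1$ and solve for $N$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
By \eqref{e:KL} and Lemma~\ref{lem:mass},
\begin{equation} \label{e:chi}
  \frac{2}{em^2}\leq\hat\Gamma(0)\leq\frac1{m^2}.
\end{equation}
For a cylinder function $F$, \eqref{e:fN} gives $\sum_x(\partial_xF(\varphi^N))^2\leq N^{-2}\|\nabla F\|_{L^2}^2$.
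Apply Proposition~\ref{prop:LSI} in finite sets $\Lambda_N$, use $\chi_{\Lambda_N}\leq\chi_n$, and let $n\to\infty$.
This gives $1/\gamma\leq e\hat\Gamma(0)$.
Conversely, the log-Sobolev inequality implies the Poincar\'e inequality, and so $\var_\nu\varphi(f)\leq\|f\|_{L^2}^2/\gamma$.
Hence $\hat\Gamma(0)\leq1/\gamma$. The claim follows from \eqref{e:chi}.
\end{proof}

\begin{proof}[Proof that $\nu^{b,\mu}$ is not Gaussian]
Use the sequence $(N,b,\mu a_b(N)/c_b)$ and finite sets $\Lambda_N$, and let $y>0$.
Raise the boundary condition from $0$ to $y$, and replace $V(t)$ by
\[
  \lambda e^{\alpha t}+\lambda e^{2\alpha y}e^{-\alpha t}=2\lambda e^{\alpha y}\cosh(\alpha(t-y)).
\]
Both changes multiply the density by an increasing function.
The new measure is the model with coupling $\lambda e^{\alpha y}$, shifted by $y$.
By FKG, \eqref{e:subgauss} and \eqref{e:chi}, for $f\geq0$ and $s>0$,
\[
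  \log\nu^{b,\mu}(e^{s\varphi(f)})\leq sy\|f\|_{L^1}+\frac{s^2\|f\|_{L^2}^2}{2m(b,\mu e^{\alpha y})^2}.
\]
Since $y$ is arbitrary, \eqref{e:mass-scaling} shows that the left-hand side is $o(s^2)$ as $s\to\infty$.
For $f\neq0$ the variable $\varphi(f)$ has positive variance, so it is not Gaussian.
\end{proof}

\subsection{Particle spectrum}
\label{sec:spectrum}

Let $F$ be a real cylinder function whose test functions are supported in $\{x_1>0\}$.
Let $\hat F\in\mathcal H$ be the vector associated with $F-\nu(F)$.
Such vectors span a dense subspace of $\Omega^\perp$, and
\begin{equation}
  (\hat F,e^{-t\mathsf H}\hat F)=\cov_\nu(\Theta F,\tau_tF).
\end{equation}

\begin{lemma} \label{lem:operator}
On $\Omega^\perp$ one has $\mathsf H\geq m$.
There is a bounded operator $U:\Omega^\perp\to L^2(\R)$ that intertwines the spatial translations and satisfies
\begin{equation} \label{e:operator}
  (\psi,\mathsf H^{-1}\psi)\leq\frac1{2m}\|\psi\|^2+2\|U\psi\|_{L^2}^2\qquad(\psi\in\Omega^\perp).
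\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:upper} to $F(\varphi^N)$, and call the resulting functions $c_n$ and $u_n$.
If $k_n/N\to t$, then $c_n(k_n)\to(\hat F,e^{-t\mathsf H}\hat F)$.
This follows from weak convergence and the uniform bound $\var\varphi^N(f)\lesssim\|f\|_{L^2}^2$.
So \eqref{e:lower-gap} and Lemma~\ref{lem:mass} give $\mathsf H\geq m$ on $\Omega^\perp$.

To pass to the limit in the sum over the line $x_1=0$, we use two bounds on $u_n$.
First, \eqref{e:newman} and \eqref{e:decay} give
\begin{equation} \label{e:u-decay}
  |u_n(x)|\leq C_Fe^{-\kappa|x|/N}.
\end{equation}
Second, with $h=-\Delta u_n$, the Cauchy--Schwarz inequality and \eqref{e:BL} give
\[
  (u_n,h)^2=\cov((\varphi,h),F)^2\leq(h,G_nh)\var F\leq(u_n,h)\var F.
\]
Thus the Dirichlet energy $(u_n,-\Delta u_n)$ is at most $\|F\|_\infty^2$.

Let $\tilde u_n$ be the piecewise bilinear function on $\R^2$ with $\tilde u_n(x/N)=u_n(x)$.
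The two bounds show that $\tilde u_n$ is bounded in $H^1(\R^2)$.
Any weak limit $u_F$ satisfies $\int u_Ff=\cov_\nu(\varphi(f),F)$ for test functions $f$, so the whole sequence converges weakly.
The trace map from $H^1(\R^2)$ to $L^2$ of a bounded segment is compact.
Together with \eqref{e:u-decay}, this gives $\tilde u_n(0,\cdot)\to u_F(0,\cdot)$ in $L^2(\R)$. Therefore
\[
  \frac1N\sum_su_n(0,s)^2=\|\tilde u_n(0,\cdot)\|_{L^2}^2+\frac1{6N}\sum_s\big(u_n(0,s+1)-u_n(0,s)\big)^2\to\|u_F(0,\cdot)\|_{L^2}^2 .
\]

By \eqref{e:BL} and $\chi_n\lesssim N^2$,
\[
  g_n(0)=\int_{-\pi}^\pi\hat G_n(p,0)\,\frac{dp}{2\pi}\lesssim\int_{-\pi}^\pi\min\{N^2,p^{-2}\}\,dp\lesssim N.
\]
So the second bound in \eqref{e:lower-gap} gives $\|u_F(0,\cdot)\|_{L^2}\leq C\|\hat F\|$, with $C$ independent of $F$.
Hence $U\hat F=u_F(0,\cdot)$ defines a bounded operator. It intertwines spatial translations by construction.

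Finally, multiply \eqref{e:upper} by $2/N$ and let $n\to\infty$.
By Fatou's lemma, the lower limit of the left-hand side is at least
$\int_0^\infty(\hat F,e^{-t\mathsf H}\hat F)\,dt=(\hat F,\mathsf H^{-1}\hat F)$.
Since $N(1-e^{-4m_n})\to4m$, we obtain \eqref{e:operator} for $\psi=\hat F$.
All three forms in \eqref{e:operator} are bounded, and they are real on pairs of such vectors.
So the inequality extends to their complex span, and then to $\Omega^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
By Lemma~\ref{lem:operator} and Lorentz invariance of the joint spectrum of $(\mathsf H,\mathsf P)$, we have $\mathsf M\geq m$ on $\Omega^\perp$.
In two dimensions, the connected Poincar\'e group has exactly one irreducible positive-energy representation of each positive mass.
Hence there are a Hilbert space $\mathcal K$ and a self-adjoint operator $\mathsf M_0$ on it such that
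\[
  \Omega^\perp\cong L^2(\R,dp)\otimes\mathcal K,\qquad\mathsf P=p\otimes1,\qquad\mathsf M=1\otimes\mathsf M_0 .
\]

Suppose that the spectral projection of $\mathsf M_0$ for $[m,2m)$ has rank at least two.
Then the same holds for $[m,m']$ with some $m'<2m$.
For a small interval $J$ around $0$, the spectral subspace $\{0<\mathsf H<2m\}$ then contains a copy of $L^2(J)\otimes\mathbb C^2$.
Every nonzero $\psi$ in this subspace has $(\psi,\mathsf H^{-1}\psi)>\|\psi\|^2/(2m)$, so $U\psi\neq0$ by \eqref{e:operator}.
But $U$ intertwines translations. In Fourier variables it therefore acts on $L^2(J)\otimes\mathbb C^2$
as multiplication by a measurable $1\times2$ matrix, and such an operator has a nontrivial kernel.
This is a contradiction.

So the rank is at most one. Since $m\in\supp\rho$ belongs to the spectrum of $\mathsf M_0$, it is a simple eigenvalue,
and $\mathsf M_0$ has no other spectrum below $2m$.
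The mass shell is thus isolated, and the field couples to it because $Z>0$.
Haag--Ruelle theory \cite[Chapter~13]{GJ} then provides two-particle scattering states, whose masses fill $[2m,\infty)$.
This proves (i).

By (i), the measure $\rho-Z\delta_m$ is supported in $[2m,\infty)$, and its total mass is at most $1-Z$.
The kernel $(-\Delta+a^2)^{-1}(x,y)$ is positive and decreasing in $a$. So \eqref{e:twopoint} follows from \eqref{e:KL}.
\end{proof}

\subsection{Approach to the self-dual point}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Let $b_n\uparrow1$ and $\mu_n=\mu/(\sqrt{8\pi}(1-b_n))$. By \eqref{e:APS} and dominated convergence,
\[
  \nu_{\D_R}^{b_n,\mu_n}(e^{\varphi(f)})\to\nu_{\D_R}^{1,\mu}(e^{\varphi(f)})\qquad(f\in C_c(\D_R)).
\]
Enumerate the pairs $(R,f)$ with $R$ rational and $f$ in a countable $L^2$-dense subset of $C_c(\D_R)$.
By Proposition~\ref{prop:local} and Lemma~\ref{lem:mass}, we can choose $N_n\geq n$ and $\lambda_n$ such that
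\[
  |N_nm_\lat(b_n,\lambda_n)-m(b_n,\mu_n)|\leq\frac1n,\qquad
  \Big|\avg{e^{\varphi^{N_n}(f)}}_{\D_R^{N_n}}-\nu_{\D_R}^{b_n,\mu_n}(e^{\varphi(f)})\Big|\leq\frac1n
\]
for the first $n$ pairs. Since $G_B\leq C_B$ entrywise, we have $\chi_{\D_R^N}\leq C_RN^2$ for all lattice parameters.
By \eqref{e:subgauss}, the Laplace functionals in \eqref{e:approx} are therefore equicontinuous in $f\in L^2$.
Hence $(N_n,b_n,\lambda_n)$ approximates $(1,\mu)$.

Lemma~\ref{lem:mass}, applied to this sequence, gives $m(b_n,\mu_n)\to m(1,\mu)$. By \eqref{e:mass-scaling},
\[
  m(b_n,\mu)=m(b_n,\mu_n)\big(\sqrt{8\pi}(1-b_n)\big)^{1/(2+2b_n^2)}.
\]
The exponent is $1/4+O(1-b_n)$, and \eqref{e:quarter} follows.
\end{proof}

\appendix

\section{The hierarchical model for $b\geq1$}
\label{app:hier}

In this appendix we use the notation and normalization of \cite{ABHZ}.
Thus $L$ is the block factor, $\epsilon$ is the ultraviolet cutoff, $X_j$ is the space of fields constant on blocks of side $L^j$,
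and $V_j$ is the renormalized potential at scale $j$.
For $b\geq1$ we take the counterterm $\mu_\epsilon=\mu\epsilon^{-2}a_b(1/\epsilon)$ of the critical or supercritical GMC.
The last question in \cite[Appendix~B]{ABHZ} asks whether $L^{2j}\He V_j(0)$ then fails to be bounded away from zero.
The argument of Lemma~\ref{lem:decay} shows that the answer is no.

\begin{proposition}
Let $b\geq1$ and $\mu>0$. There is $c>0$ such that $L^{2j}\He V_j(\varphi)\geq c$ on $X_j$,
for all $j\geq0$, all $\varphi\in X_j$ and all small $\epsilon$.
\end{proposition}

\begin{proof}
Let $B$ be a unit block, and let $\zeta$ be the part of the hierarchical free field coming from negative scales.
The variables $Y_\epsilon^\pm=(\mu_\epsilon/8b^2)\int_Be^{\pm2b\zeta}$ are normalized partition functions of a Gaussian branching random walk.
Each converges in law to a variable with values in $(0,\infty)$, by \cite{AS} for $b=1$ and by \cite{Mad} for $b>1$.
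The function
\[
  w_\epsilon(y)=\E\exp\big[-e^{2by}Y_\epsilon^+-e^{-2by}Y_\epsilon^-\big]
\]
is even and log-concave, hence nonincreasing in $|y|$.
By tightness of $\log Y_\epsilon^\pm$, there are $c_1>0$ and $y_1>1$, independent of $\epsilon$,
such that $w_\epsilon(1)\geq2c_1$ and $w_\epsilon(y_1)\leq c_1$.

Let $\xi$ be a standard Gaussian variable and $\sigma^2=\log L$.
Then $V_0(B,y)=-\log\E\,w_\epsilon(y+\sigma\xi)$. By Gaussian integration by parts,
\[
  \partial_y^2V_0(B,0)=-\frac{\cov(\xi^2,w_\epsilon(\sigma\xi))}{\sigma^2\,\E\,w_\epsilon(\sigma\xi)}.
\]
The denominator is at most $\sigma^2$. By the properties of $w_\epsilon$, the covariance is negative and bounded away from zero uniformly in $\epsilon$.
This is the claim for $j=0$ and $\varphi=0$.

To conclude, we use two facts from \cite[Section~2]{ABHZ}, whose proofs do not depend on $b$ or on the counterterm.
First, $\He V_j(\varphi)\geq\He V_j(0)$ on $X_j$.
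Second, let $\gamma_j=L^{2j}\log L$. A uniform lower bound $\rho_j$ on $\gamma_j\He V_j$ implies
the lower bound $\rho_{j+1}=L^2\rho_j/(1+L^2\rho_j)$ at the next scale.
This recursion preserves the bound $\rho_j\geq\min\{\rho_0,1-L^{-2}\}$.
\end{proof}

\section{Relation to predictions in physics and questions}
\label{app:questions}

The conjectured mass formula, see \cite{Zam,KLM}, vanishes like $(1-b)^{1/4}$ at fixed $\mu$.
Theorem~\ref{thm:main}(iv) confirms this exponent.
Its proof shows that the zero comes from the normalization of the subcritical GMC in \eqref{e:APS}.
It disappears when $\mu$ is rescaled by $1/(1-b)$, and so it does not signal a massless theory at $b=1$.

For $b>1$, Theorem~\ref{thm:lattice} shows that the lattice model freezes: its scaling limit is the massive model with $b=1$.
This concerns the measure \eqref{e:lattice}. It says nothing about modified definitions with a background charge, as in \cite{BeLe}.
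The following questions remain open.

\begin{question}
Are $m(b,1)$ and the Haag--Ruelle $S$-matrix of $\nu^{b,\mu}$ given by the conjectured formulas? Is the theory asymptotically complete?
\end{question}

\begin{question}
The field is odd and two-particle states are even.
Can $4m^2$ in \eqref{e:twopoint} accordingly be replaced by $9m^2$?
\end{question}

\end{document}
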